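\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{example}[definition]{Example}
\newtheorem{question}[definition]{Question}

\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\epsilon{\varepsilon}
\def\mf{\mathfrak}
\def\mc{\mathcal}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Bow}{Bow}
\DeclareMathOperator{\pr}{pr}
\newcommand{\inner}[2]{\langle #1,#2\rangle}

\title{Minimal Entropy and Homogeneity\\ for Actions of Simple Lie Groups}
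\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that entropy invariants recognize homogeneous spaces among all probability preserving actions of a non-compact simple Lie group $G$. A unipotent flow on $G/\Gamma$ is known to have orbit growth $T^R$, with $R$ given by its Jordan blocks. We prove that its growth in any nontrivial ergodic action of $G$ is at least $T^R$, and is exactly of this order if and only if the action is a double coset space $K\backslash(G\times H)/\Lambda$, with $H$ locally compact and $\Lambda$ a lattice. When $G$ has real rank at least two, the same actions are characterized by the Kolmogorov--Sinai entropy of a single diagonal element, and all other actions are separated from them by a uniform entropy gap. No smooth or geometric structure is assumed. The gap is deduced from a stability theorem for approximate joinings.
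\end{abstract}

\section{Introduction}

Entropy is usually computed from a known structure. Much more rarely can a structure be recovered from entropy. The basic example of the second kind belongs to elliptic dynamics. By a theorem of S. Ferenczi \cite{Fer}, an ergodic system has bounded orbit growth in the sense of A. Katok and J.-P. Thouvenot \cite{KT} exactly when it is a Kronecker system, that is, a translation of a compact abelian group. In parabolic dynamics the models are unipotent flows on homogeneous spaces. A. Kanigowski, K. Vinhage and D. Wei \cite{KVW} showed that their orbit growth is $T^R$, for an integer $R$ read off from the adjoint representation. This computation was extended to abelian unipotent actions in \cite{KKVW} and to $S$-arithmetic spaces in \cite{Imo}. It is natural to ask for a converse: does this growth force a system to be homogeneous?

We prove such a converse for flows contained in a measure preserving action of a simple Lie group $G$ (Theorem \ref{thm:slow}). The rate $T^R$ is a universal lower bound, and from an action which attains it we reconstruct a locally compact group and a lattice. In higher rank we prove a stronger form of rigidity for ordinary entropy (Theorem \ref{thm:gap}). The entropy of a diagonal element is always at least its entropy on $G/\Gamma$, and the action is homogeneous as soon as the ratio of the two is less than $1+\kappa(G)$.

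These results belong to Zimmer's program of showing that actions of large groups are algebraic. For smooth volume preserving actions in higher rank, cocycle superrigidity restricts the possible values of entropy \cite[\S9.4]{Zim}, and F. Rodriguez Hertz and Z. Wang \cite{RHW} recently classified real-analytic lattice actions preserving an ergodic volume. Such arguments begin with the derivative cocycle, which is not available here. For abstract actions, A. Lubotzky and R. Zimmer \cite{LZ} constructed a maximal arithmetic quotient under a finite entropy assumption, but this quotient is allowed to be trivial. Lattices and cut-and-project structures have also been recovered from special assumptions on a cross-section or its return times; see \cite{BHK,ABC} and the work on approximate lattices \cite{Hru,Mac}. The closest precedents for our gap are the theorems of Zimmer \cite{Zim2} and of A. Furman and Y. Shalom \cite{FS} relating entropy to discrete spectrum for Kazhdan groups. Discrete spectrum cannot play this role for a connected simple group, all of whose nontrivial ergodic actions are mixing. One has to discount the entropy produced inside the orbits, and then control the drift of nearby orbits along each other. This is done by our stability theorem (Theorem \ref{thm:stab}).

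\paragraph{Plan of the paper.}
Sections \ref{sec:defs}--\ref{sec:examples} contain the definitions, the main theorems and examples. Section \ref{sec:prelim} introduces a transverse measure on pairs of points. In Section \ref{sec:hamming} we estimate Hamming balls and show that minimal growth allows many pairs of orbits to be synchronized. In Section \ref{sec:joinings} we turn synchronized orbits into $G$-invariant joinings, and in Section \ref{sec:model} we build the homogeneous model, completing the proof of Theorem \ref{thm:slow}. Section \ref{sec:stability} proves the stability theorem and Section \ref{sec:gap} deduces Theorem \ref{thm:gap}. Section \ref{sec:calc} treats a rank one example.

\subsection{The Invariants and the Models}\label{sec:defs}

Throughout, $G$ is a connected, non-compact, simple Lie group with trivial center and Lie algebra $\mf g$. A {\it $G$-space} is a standard probability space $(X,\mu)$, not reduced to a point, with an ergodic measure preserving Borel action of $G$.

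Let $u_t=\exp(tU)$, where $U\in\mf g$ is nonzero and $\ad_U$ is nilpotent. Given a finite partition $\mc P$ of $X$, the {\it Hamming distance} of $x,y$ at time $T$ is the proportion of $t\in[0,T]$ for which $u_tx$ and $u_ty$ lie in different atoms. Let $S(\mc P,T,\epsilon)$ be the least number of Hamming balls of radius $\epsilon$ covering a set of measure greater than $1-\epsilon$. The {\it polynomial slow entropy} of the flow is $\sup_{\mc P,\epsilon}\limsup_T \log S(\mc P,T,\epsilon)/\log T$. If the Jordan blocks of $\ad_U$ have sizes $m_1+1,\dots,m_n+1$, put
\[ R=\sum_{i=1}^n m_i(m_i+1)/2 . \]
By \cite{KVW}, this is the polynomial slow entropy on $G/\Gamma$ for every lattice $\Gamma$.

Let $A$ be a maximal connected $\R$-diagonalizable subgroup of $G$. For $a\in A$, let $h_\mu(a)$ be its Kolmogorov--Sinai entropy on $X$. Its entropy on $G/\Gamma$ is the following sum over the restricted roots:
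\[ J(a)=\sum_\alpha \dim\mf g_\alpha\cdot\max\{\alpha(\log a),0\}. \]

\begin{definition}
A $G$-space is {\it Kronecker} if it is isomorphic to the action of $G$ by left translations on $K\backslash(G\times H)/\Lambda$, where $H$ is a locally compact second countable group, $K\subset H$ is a compact subgroup and $\Lambda\subset G\times H$ is a lattice.
\end{definition}

With $\R$ in place of $G$, this construction gives the classical Kronecker flows. The spaces $(G\times H)/\Lambda$ are also known as cut-and-project systems.

\subsection{Statement of the Main Theorems}

\begin{theorem}\label{thm:slow}
Let $X$ be a $G$-space. There are $\mc P$ and $\epsilon>0$ with $\liminf_{T\to\infty}S(\mc P,T,\epsilon)/T^R>0$. Moreover, the following are equivalent:
\begin{enumerate}[(i)]
\item $\liminf_{T\to\infty}S(\mc P,T,\epsilon)/T^R<\infty$ for all $\mc P$ and $\epsilon>0$;
\item $\limsup_{T\to\infty}S(\mc P,T,\epsilon)/T^R<\infty$ for all $\mc P$ and $\epsilon>0$;
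\item $X$ is Kronecker.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:gap}
Suppose that $G$ has real rank at least two. There is $\kappa=\kappa(G)>0$ such that every $G$-space $(X,\mu)$ satisfies exactly one of the following:
\begin{enumerate}[(i)]
\item $X$ is Kronecker, and $h_\mu(a)=J(a)$ for all $a\in A$;
\item $h_\mu(a)\ge(1+\kappa)J(a)$ for all $a\in A$.
\end{enumerate}
\end{theorem}

In both theorems the hypothesis concerns one flow or one transformation, and the conclusion describes the whole action. For instance, since orbit growth and entropy do not increase under factors, we get:

\begin{corollary}
If the flow $(u_t)$ on a $G$-space $X$ is a factor, merely as a flow, of $(u_t)$ on a Kronecker $G$-space, then $X$ is Kronecker. In real rank at least two the same holds with the flow replaced by any one element $a\in A\setminus\{e\}$.
\end{corollary}

\subsection{Examples}\label{sec:examples}

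\begin{example}
The spaces $G/\Gamma$ are Kronecker. So are the actions induced from homomorphisms of $\Gamma$ with dense image in a compact group, and the action of one factor on an irreducible $S$-arithmetic quotient. The action of $SL(3,\R)$ on $(SL(3,\R)\ltimes\R^3)/(SL(3,\Z)\ltimes\Z^3)$ is not Kronecker: the representation on $\R^3$ adds to both entropies.
\end{example}

\begin{example}\label{ex:rankone}
Let $G=PSL(2,\R)$, so that $R=3$. Let $\Gamma$ be a torsion-free cocompact lattice and $\chi:\Gamma\to\Z$ a surjective homomorphism. Let $\gamma\in\Gamma$ act on $\T^2$ by $f^{\chi(\gamma)}$, where $f(\xi_1,\xi_2)=(\xi_1+\alpha,\xi_2+\xi_1)$ and $\alpha$ is irrational. Let $X=(G\times\T^2)/\Gamma$ be the induced $G$-space.
\end{example}

\begin{proposition}\label{prop:example}
In Example \ref{ex:rankone}, $S(\mc P,T,\epsilon)=O(T^3\log T)$ for all $\mc P,\epsilon$, and $h_\mu(a)=J(a)$ for all $a\in A$. However, $X$ is not Kronecker.
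\end{proposition}

Thus the rank assumption cannot be dropped from Theorem \ref{thm:gap}, and the order of growth in Theorem \ref{thm:slow} cannot in general be replaced by its exponent. We leave the following open.

\begin{question}
In real rank at least two, is every $G$-space with polynomial slow entropy $R$ Kronecker? Does Theorem \ref{thm:gap} hold for the Kazhdan groups of rank one?
\end{question}

\section{Preliminaries on $G$-Spaces}\label{sec:prelim}

\subsection{Metrics and Bowen Sets}

We may assume that $X$ is a compact metric space, with metric $\rho\le1$, and that the action is continuous \cite[Theorem 2.1.19]{Zim}. By the Howe--Moore theorem every $G$-space is mixing, so $(u_t)$ is ergodic. Almost every stabilizer is discrete, and in real rank at least two the action is either essentially free or isomorphic to $G/\Gamma$ for a lattice $\Gamma$ \cite{SZ}. The continuous function $g\mapsto\int\rho(x,gx)\,d\mu$ vanishes only at $e$, and by mixing it has a positive limit at infinity. Hence
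\begin{equation}\label{eq:proper}
\int\rho(x,g_nx)\,d\mu\to0\quad\Longrightarrow\quad g_n\to e .
\end{equation}

Fix a right-invariant Riemannian metric on $G$, with Haar measure $\vol$. Let $|g|$ be the distance from $g$ to $e$, and $O_r=\{g:|g|<r\}$. For small $r$ put
\[ \Bow_T(r)=\exp\{Y\in\mf g:\|\Ad(u_t)Y\|<r\text{ for }0\le t\le T\}. \]
The computation of \cite[Section 3]{KVW} gives, for $T\ge1$,
\begin{equation}\label{eq:bowen}
\vol(\Bow_T(r))\asymp_r T^{-R}.
\end{equation}
Similarly, if $O'$ is a sufficiently small neighborhood of $e$, then uniformly in $b\in A$,
\begin{equation}\label{eq:bowenA}
\vol(O'\cap b^{-1}O'b)\asymp_{O'} e^{-J(b)} .
\end{equation}
Indeed, near the identity of $G\subset GL(\mf g)$ the logarithm is a power series and commutes with conjugation, so one can compute in the root space decomposition.

\subsection{The Transverse Measure on Pairs}

Write $\mu^2=\mu\times\mu$. We use two actions on pairs $w=(x,y)$, the diagonal action and the {\it displacement}:
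\[ g\cdot w=(gx,gy),\qquad g*w=(x,gy). \]
Let $\dist(w,w')=\inf\{|g|:w'=g*w\}\in[0,\infty]$. The diagonal action of $g$ multiplies this distance by at most $\|\Ad(g)\|$. A set $B\subset X\times X$ is {\it $r$-separated} if $w\in B$, $g*w\in B$ and $|g|<r$ imply $g=e$. For a Borel set $B$, define
\[ m(B)=\frac1{\vol(O')}\int\#\{g\in O':g*w\in B\}\,d\mu^2(w), \]
where $O'$ is a bounded neighborhood of $e$. By Fubini's theorem and unimodularity this does not depend on $O'$. On separated sets $m$ is finite, and is the usual transverse measure of $\mu^2$ for the displacement action (see \cite{KPV,BHK}). It has the following standard properties. Here and below, sets defined by a quantifier over $G$ are analytic or coanalytic, and hence measurable.

\begin{enumerate}[(M1)]
\item $m$ is $G\times G$-invariant, and $m(B)=0$ if and only if $\mu^2(G*B)=0$.
\item If $m(B)<\infty$, then $\{g:g*w\in B\}$ is locally finite for $m$-almost every $w\in X\times X$. In particular $B$ is, up to a null set, an increasing union of separated sets.
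\item If $B$ is $2r$-separated and $E\subset O_r*B$, then $\mu^2(E)=\int_B\vol\{g\in O_r:g*w\in E\}\,dm(w)$.
\item Injective Borel maps of the form $w\mapsto c(w)*w$ preserve $m$.
\end{enumerate}

\begin{lemma}\label{lem:cont}
If $B$ is separated, then $\dist(h\cdot w,B)\to0$ in $m$-measure on $B$ as $h\to e$.
\end{lemma}

\begin{proof}
Let $r$ be small, $E=O_r*B$, and $h$ close to $e$. If $\dist(h\cdot w,B)>3r$, then $h\cdot(O_r*w)$ misses $E$. By (M3), such $w\in B$ have measure at most $\mu^2(h\cdot E\setminus E)/\vol(O_r)$. This tends to zero as $h\to e$.
\end{proof}

\section{Hamming Balls of Unipotent Flows}\label{sec:hamming}

For a pair $w$ put
\[ \rho_T(w)=\frac1T\int_0^T\rho(u_t\cdot w)\,dt,\qquad d(w)=\limsup_{T\to\infty}\rho_T(w). \]
``Generic'' always refers to forward orbits of $(u_t)$.

\subsection{The Lower Bound}

We adapt the polynomial divergence argument of \cite{KVW}. Choose a small $r_0>0$ and a compact set $X^*$ of $\mu$-generic points, with $\mu(X^*)>0.99$, such that $\exp(Y)x\ne x$ for $x\in X^*$ and $0<\|Y\|\le r_0$. By the Remez inequality there is $r_1>0$ such that a $\mf g$-valued polynomial of degree at most $\dim\mf g$ which has norm $r_0$ at $\tau$ has norm at least $r_1$ on half of $[0,\tau]$. By compactness,
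\[ 100\,\epsilon_0:=\min\{\rho(x,y)+\rho(x,\exp(Y)y):x\in X^*,\ y\in X,\ r_1\le\|Y\|\le r_0\}>0 . \]
Fix a compact symmetric neighborhood $O$ of $e$ with $O^2\subset\exp\{\|Y\|<r_0\}$.

Let $X_T$ be the set of $x$ such that $u_tx\in X^*$ for at least $99\%$ of $t\in[0,T]$. Almost every $x$ lies in $X_T$ for all large $T$. Let $E_T(\epsilon)$ be the closed set of pairs $(x,y)$ such that, for {\it every} $0<\tau\le T$, we have $\rho_\tau(x,y)\le\epsilon$ and $u_tx\in X^*$ for at least $90\%$ of $t\in[0,\tau]$. Applying the one-sided Hardy--Littlewood maximal inequality to each of these two conditions gives
\begin{equation}\label{eq:maximal}
x\in X_{2T},\ \ \rho_{2T}(x,y)\le\epsilon\quad\Longrightarrow\quad|\{s\in[0,T]:u_s\cdot(x,y)\in E_T(10\epsilon)\}|\ge0.6\,T .
\end{equation}

\begin{lemma}\label{lem:ball}
There is $C$ such that for all $T\ge2$:
\begin{enumerate}[(a)]
\item $\vol\{g\in O:g*w\in E_T(10\epsilon_0)\}\le CT^{-R}$ for every pair $w$;
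\item $\mu\{y:\rho_T(x,y)\le\epsilon_0\}\le CT^{-R}$ for every $x\in X_T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $w$ and $w'=\exp(Y)*w$ lie in $E_T(10\epsilon_0)$, with $\|Y\|<r_0$. We claim that $\exp(Y)\in\Bow_T(r_0)$. Otherwise let $\tau\le T$ be the first time with $\|\Ad(u_\tau)Y\|=r_0$. For at least $40\%$ of $t\in[0,\tau]$ we have both $u_tx\in X^*$ and $r_1\le\|\Ad(u_t)Y\|\le r_0$. Thus $\rho_\tau(w)+\rho_\tau(w')\ge40\epsilon_0$, a contradiction. Now (a) follows from \eqref{eq:bowen}.

Integrating (a) in $y$ gives $\mu\{y:(x,y)\in E_T(10\epsilon_0)\}\le CT^{-R}$ for every $x$. Together with \eqref{eq:maximal} and Fubini's theorem, this gives (b).
\end{proof}

Take $\mc P$ with atoms of diameter less than $\epsilon=\epsilon_0/3$. A Hamming ball of radius $\epsilon$ has $\rho_T$-diameter at most $\epsilon_0$, so if it meets $X_T$ it has measure at most $CT^{-R}$. Since $\mu(X_T)\to1$, this proves the first assertion of Theorem \ref{thm:slow}.

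\subsection{Synchronization}

\begin{definition}
Let $\mc W(\epsilon)$ be the set of pairs $w$ of $\mu$-generic points with $d(w)\le\epsilon$. We call $X$ {\it synchronizable} if $m(\mc W(\epsilon))>0$ for every $\epsilon>0$.
\end{definition}

By (M1) this means that, with positive probability, one of two independent points can be moved along its $G$-orbit so that it stays close to the other, on average, forever.

\begin{proposition}\label{prop:sync}
Condition (i) of Theorem \ref{thm:slow} implies that $X$ is synchronizable.
\end{proposition}

\begin{proof}
Let $\epsilon\le\epsilon_0$. Apply (i) with radius $\epsilon/3$ to a partition with atoms of diameter less than $\epsilon/3$. Along a sequence $T\to\infty$, a subset of $X_{2T}$ of measure at least $1/2$ splits into $O(T^R)$ pieces of $\rho_{2T}$-diameter at most $\epsilon$. By Cauchy--Schwarz,
\[ \mu^2\{w\in X_{2T}\times X_{2T}:\rho_{2T}(w)\le\epsilon\}\ge cT^{-R}. \]
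By \eqref{eq:maximal}, each such pair spends at least half of $[0,T]$ in the compact set $E'_T=E_T(10\epsilon)\cap(X^*\times X^*)$. So $\mu^2(E_T')\ge cT^{-R}/2$. By Lemma \ref{lem:ball}(a),
\[ \vol(O)\,\mu^2(E'_T)=\int\vol\{g\in O:g*w\in E'_T\}\,d\mu^2(w)\le CT^{-R}\mu^2(O*E'_T). \]
The decreasing sets $O*E'_T$ therefore have an intersection of positive measure. By compactness it equals $O*\bigcap_TE'_T$, which lies in $O*\mc W(10\epsilon)$.
\end{proof}

\subsection{Orbit Growth of Kronecker Spaces}

\begin{proposition}\label{prop:upper}
If $X$ is Kronecker, then $S(\mc P,T,\epsilon)=O(T^R)$ for all $\mc P,\epsilon$, and $h_\mu(a)\le J(a)$ for all $a\in A$.
\end{proposition}

\begin{proof}
We may assume $X=(G\times H)/\Lambda$. By Lusin's theorem there are a compact set $X'$ of measure greater than $1-\epsilon^2/6$ and a neighborhood $\mc V$ of the identity in $G\times H$ such that points $x,y\in X'$ with $y\in\mc Vx$ lie in the same atom. Outside a set of measure $\epsilon/2$, points spend a proportion at least $1-\epsilon/3$ of $[0,T]$ in $X'$. Call such points good.

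Let $\mc B=\Bow_T(r)\times O_H$, where $r$ and the symmetric neighborhood $O_H\subset H$ are so small, independently of $T$, that $u_t\mc B^4u_{-t}\subset\mc V$ for $0\le t\le T$. Let $Q\subset G\times H$ be a compact set whose image in $X$ has measure greater than $1-\epsilon/2$. A maximal disjoint family of translates $\mc Bg_i$, $g_i\in Q$, has $O(T^R)$ members by \eqref{eq:bowen}, and the sets $\mc B^2g_i$ cover $Q$. Two good points in the image of one $\mc B^2g_i$ have Hamming distance at most $2\epsilon/3$. This proves the first claim.

For $n$ iterates of $a$, the same argument gives $O(e^{nJ(a)})$ Hamming balls. Entropy is the exponential growth rate of these covering numbers \cite{KT}, so $h_\mu(a)\le J(a)$.
\end{proof}

\section{From Synchronized Orbits to Invariant Joinings}\label{sec:joinings}

For a measure $\lambda$ on pairs, write $\rho(\lambda)=\int\rho\,d\lambda$. In this section we prove:

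\begin{proposition}\label{prop:joinings}
If $X$ is synchronizable, then for every $\epsilon>0$ there is a set $B$ with $0<m(B)<\infty$ such that $m|_B$ is an integral of ergodic $G$-invariant self-joinings $\lambda$ with $\rho(\lambda)<\epsilon$.
\end{proposition}

Complete $U$ to a triple with $[D,U]=2U$, $[D,V]=-2V$, $[U,V]=D$. Put $v_s=\exp(sV)$ and $a(c)=\exp((\log c)D)$. A computation in $SL(2,\R)$ gives, for $s,t\ge0$,
\begin{equation}\label{eq:sl2}
u_tv_s=v_{s/(1+st)}\,a(1+st)\,u_{t/(1+st)} .
\end{equation}
Let $Z\subset G$ be the centralizer of $U$, with Lie algebra $\mf z$. The subalgebra $\mf z_+=\mf z\cap[U,\mf g]$ is the sum of the eigenspaces of $\ad_D|_{\mf z}$ with positive eigenvalue.

Let $\mc J$ be the set of ergodic self-joinings of the flow $(u_t)$. For $\lambda\in\mc J$, let $S_\lambda\subset G\times G$ be its stabilizer, with Lie algebra $\mf s_\lambda$.

\begin{lemma}\label{lem:small}
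There is $\epsilon_1\in(0,\epsilon_0/2)$ such that $S_\lambda\cap(\{e\}\times G)$ is trivial when $\rho(\lambda)<\epsilon_1$. As $\rho(\lambda)\to0$, we have $\|Y'-Y\|\le o(1)\|Y\|$ uniformly for $(Y,Y')\in\mf s_\lambda$.
\end{lemma}

\begin{proof}
If $(g,g')\in S_\lambda$, then $\int\rho(gy,g'y)\,d\mu\le\int\rho(gx,gy)\,d\lambda+\rho(\lambda)$. By \eqref{eq:proper}, $g'g^{-1}\to e$ as $\rho(\lambda)\to0$, uniformly for $g$ in a compact set. The first claim follows because $G$ has no small subgroups. The second follows by taking $(g,g')=(\exp tY,\exp tY')$ with $\|tY\|\le r_0/2$.
\end{proof}

\subsection{Slices of Joinings}

\begin{lemma}\label{lem:count}
Let $T_k\to\infty$, and let $B$ be a Borel set on which $\limsup_k\rho_{T_k}<\epsilon_0/2$. Suppose that $w\in B$, $z*w\in B$ and $z\in Z$ imply $z=e$. Then $m(B)<\infty$.
\end{lemma}

\begin{proof}
Choose $r$ so that the elements of $\exp\{\|Y\|<r\}$ lie in $O$ and move all points of $X$ by less than $\epsilon_0/2$. Let $g_1,\dots,g_n\in O$ be distinct, with $g_i*w\in B$. For $i\ne j$ we have $g_ig_j^{-1}\notin Z$, so the polynomial $t\mapsto\Ad(u_tg_ig_j^{-1}u_{-t})$ is unbounded. Hence, for large $k$, the sets $\Bow_{T_k}(r)g_i$ are disjoint, and $\rho_{T_k}(g*w)\le\epsilon_0$ for all $g$ in them. By \eqref{eq:bowen},
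\[ \#\{g\in O:g*w\in B\}\le C\liminf_k T_k^R\vol\{g\in O^2:\rho_{T_k}(g*w)\le\epsilon_0\}. \]
For almost every $x$, the integral of the right side in $y$ is bounded by a constant, by Fatou's lemma and Lemma \ref{lem:ball}(b).
\end{proof}

A {\it slice} is a Borel set $\mc S\subset\{\lambda\in\mc J:\rho(\lambda)<\epsilon_1\}$ such that $\lambda\in\mc S$, $z*\lambda\in\mc S$ and $z\in Z$ imply $z=e$. Let $B(\mc S)$ be the set of pairs $w$ which are generic for some $\lambda_w\in\mc S$. It is flow invariant, and it has finite measure by Lemma \ref{lem:count}. If $\hat m$ is the image of $m|_{B(\mc S)}$ under $w\mapsto\lambda_w$, the ergodic decomposition reads
\begin{equation}\label{eq:decomp}
m|_{B(\mc S)}=\int_{\mc S}\lambda\,d\hat m(\lambda).
\end{equation}
We can {\it adjust} a slice by replacing each $\lambda$ with $z(\lambda)*\lambda$, where $z(\lambda)\in Z$ is Borel and the bound on $\rho$ is retained. The result is again a slice, and by (M4) the operation preserves $\hat m$.

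\begin{lemma}\label{lem:slice}
If $X$ is synchronizable, there are slices with $\hat m(\mc S)>0$ and $\sup_{\mc S}\rho(\lambda)$ arbitrarily small.
\end{lemma}

\begin{proof}
For a pair $w$ of $\mu$-generic points, let $C(w)=\{z\in Z:d(z*w)\le\epsilon\}$. This set is closed. If $z,z'\in C(w)$, then $\int\rho(zy,z'y)\,d\mu\le2\epsilon$. By \eqref{eq:proper}, the diameter of $C(w)$ in the right-invariant metric of $Z$ tends to zero with $\epsilon$. For small $\epsilon$, a nonempty $C(w)$ thus has a unique circumcenter. Let $B$ be the Borel set of pairs for which this circumcenter is $e$. On $B$, the function $d$ tends to zero uniformly with $\epsilon$.

We have $C(u_t\cdot w)=C(w)$ and $C(z*w)=C(w)z^{-1}$. Therefore $B$ is flow invariant, satisfies Lemma \ref{lem:count}, and $\mc W(\epsilon)\subset Z*B$. So $0<m(B)<\infty$, and almost every point of $B$ is generic for an element of $\mc J$. Take for $\mc S$ the set of $\lambda\in\mc J$ for which $\{z\in Z:\rho(z*\lambda)\le\epsilon\}$ is nonempty with circumcenter $e$.
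\end{proof}

\subsection{Additional Invariance}

The next lemma uses the shearing argument of M. Ratner \cite{Rat}. On a homogeneous space, nearby points differ by a small group element. Lemma \ref{lem:cont} is our substitute for this fact.

\begin{lemma}\label{lem:drift}
For $\hat m$-almost every $\lambda$ in a slice, $\mf s_\lambda$ contains an element $(D,D+Y_0)$ with $Y_0\in\mf z_+$, and the first projection of $\mf s_\lambda$ contains $\mf z_+$.
\end{lemma}

\begin{proof}
We use two kinds of sequences $h_k\to e$, and write $u_th_k=n_k(t)u_{\sigma_k(t)}$.
\begin{itemize}
\item Let $h_k=v_{1/k}$ and $\sigma_k(t)=t/(1+t/k)$. By \eqref{eq:sl2}, $n_k(ks)\to n(s):=a(1+s)$.
\item Let $h_k=\exp(Y/k)$, where $[U,Y]$ belongs to a fixed basis of $\mf z_+$, and $\sigma_k(t)=t$. Then $n_k(ks)\to n(s):=\exp(s[U,Y])$.
\end{itemize}
In both cases the convergence is uniform for $s\in[0,1]$. It suffices to show that $\mf s_\lambda$ almost surely contains $(n'(0),n'(0)+Y_0)$ for some $Y_0\in\mf z_+$.

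By (M2) and the theorems of Lusin and Egorov, $B(\mc S)$ is exhausted up to a null set by compact separated sets $B'$ on which $\lambda_w$ is continuous and the ergodic averages of each continuous function converge uniformly. By Lemma \ref{lem:cont}, for almost every $w\in B'$ there are $Y_k\to0$ such that, along a subsequence, $w_k=\exp(Y_k)*(h_k\cdot w)\in B'$. Then $\lambda_{w_k}\to\lambda:=\lambda_w$, and
\begin{equation}\label{eq:drift}
u_t\cdot w_k=\big(n_k(t),\ \exp(\Ad(u_t)Y_k)\,n_k(t)\big)\,(u_{\sigma_k(t)}\cdot w).
\end{equation}
Let $T_k\le k$ be maximal with $\|\Ad(u_t)Y_k\|\le1$ on $[0,T_k]$. Then $T_k\to\infty$. After passing to a subsequence, $T_k/k\to c\in[0,1]$, and the polynomials $s\mapsto\Ad(u_{sT_k})Y_k$ converge to a polynomial $q$ with $q(0)=0$. Their coefficients $T_k^j\ad_U^jY_k/j!$ are bounded, so $\ad_U$ applied to each of them is $O(1/T_k)$. Thus $q$ takes values in $\mf z_+$.

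Put $g(s)=(n(cs),\exp(q(s))n(cs))$. Average a continuous function $f$ over both sides of \eqref{eq:drift}, for $t\in[s_1T_k,s_2T_k]$ with $0<s_1<s_2\le1$. The maps $s\mapsto\sigma_k(sT_k)/T_k$ converge in $C^1$ to a map with positive derivative. So uniform genericity gives
\[ \int f\,d\lambda=\frac1{s_2-s_1}\int_{s_1}^{s_2}\int f\circ g(s)\,d\lambda\,ds . \]
Hence $g(s)\in S_\lambda$ for $0\le s\le1$. If $c=0$, then $\|q(1)\|=1$ and $g(s)=(e,\exp q(s))$, contradicting Lemma \ref{lem:small}. So $c>0$, and $g'(0)/c$ is the required element.
\end{proof}

\begin{lemma}\label{lem:opposite}
Suppose that all joinings in a slice $\mc S$ are invariant under the diagonal action of $\{a(c)\}$. Then $\hat m$-almost all of them are invariant under the diagonal action of $\{v_s\}$.
\end{lemma}

\begin{proof}
Let $\lambda\in\mc S$, let $f$ be continuous, and put $f_L(w)=\frac1L\int_0^Lf(u_t\cdot w)\,dt$. By \eqref{eq:sl2}, $u_tv_1=v_{1/(1+t)}p_t$, where $p_t$ preserves $\lambda$. For fixed $L$, therefore, $f_L(u_tv_1\cdot w)-f_L(p_t\cdot w)\to0$ uniformly as $t\to\infty$. Averaging in $t$,
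\[ \limsup_{T\to\infty}\Big\|f_T\circ v_1-\int f\,d\lambda\Big\|_{L^1(\lambda)}\le\Big\|f_L-\int f\,d\lambda\Big\|_{L^1(\lambda)}, \]
and the right side tends to zero as $L\to\infty$. By \eqref{eq:decomp} and a diagonal argument, there is a single sequence $T_k\to\infty$ such that, for almost every $w\in B(\mc S)$, the empirical measures of $v_1\cdot w$ converge to $\lambda_w$ along $T_k$.

Let $B^+$ be the set of all pairs whose empirical measures converge along $T_k$ to an element of $\mc S$. It is flow invariant, and $m(B^+)<\infty$ by Lemma \ref{lem:count}. The ergodic theorem gives $m(B^+\setminus B(\mc S))=0$. As $v_1$ preserves $m$, it follows that $v_1\cdot w\in B(\mc S)$ and $\lambda_{v_1\cdot w}=\lambda_w$ for almost every $w\in B(\mc S)$. So $v_1$ preserves the finite measure $m|_{B(\mc S')}$ for every Borel $\mc S'\subset\mc S$. By \eqref{eq:decomp}, it preserves almost every $\lambda$. Conjugating by $a(c)$ and taking inverses gives all $v_s$.
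\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:joinings}]
Take a slice from Lemma \ref{lem:slice} with $\sup\rho(\lambda)$ very small. We discard $\hat m$-null sets as needed. By Lemma \ref{lem:small}, the vector $Y_0$ of Lemma \ref{lem:drift} is unique and small. Since $\ad_D$ is invertible on $\mf z_+$, the inverse function theorem gives a unique small $z\in\exp\mf z_+$ with $\Ad(z)(D+Y_0)=D$. Adjust the slice by $z$. By Lemma \ref{lem:opposite}, $\mf s_\lambda$ now contains the diagonal copy of $\mf{sl}(2,\R)=\langle U,D,V\rangle$.

The first projection of $\mf s_\lambda$ is a subalgebra containing $\mf{sl}(2,\R)$ and $\mf z_+$. So it contains every nontrivial irreducible $\mf{sl}(2,\R)$-submodule of $\mf g$. The subalgebra generated by these submodules is normalized by the centralizer of $\mf{sl}(2,\R)$. It is therefore an ideal, and equals $\mf g$. By Lemma \ref{lem:small}, $\mf s_\lambda$ is the graph of an automorphism of $\mf g$ close to the identity. This automorphism fixes $U$, so it is $\Ad(z')$ for a unique small $z'\in Z$. After adjusting by $(z')^{-1}$, the joinings are $G$-invariant. We conclude by \eqref{eq:decomp}.
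\end{proof}

\section{Construction of the Homogeneous Model}\label{sec:model}

\begin{proposition}\label{prop:model}
A synchronizable $G$-space is Kronecker.
\end{proposition}

We assume throughout this section that $X$ is synchronizable. We build an extension of $X$ in which all ergodic $G$-invariant joinings near the diagonal come from automorphisms, in the spirit of W. Veech's work on group extensions \cite{Vee}.

For a $G$-space $(Y,\nu)$, let $\mc F(Y)$ be the set of $G$-factor maps $Y\to X$, modulo null sets. It is complete and separable for the metric $\bar\rho(\psi,\psi')=\int\rho(\psi,\psi')\,d\nu$. If $Y'$ is an extension of $Y$ (always an ergodic one), then $\mc F(Y)$ embeds isometrically in $\mc F(Y')$. Put $\epsilon_2=\epsilon_0/4$.

\begin{lemma}\label{lem:compact}
For $0<\delta<\epsilon_2$ there is $N(\delta)$, independent of $Y$, such that a closed ball of radius $2\epsilon_2$ in $\mc F(Y)$ contains at most $N(\delta)$ points at mutual distances at least $3\delta$.
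\end{lemma}

\begin{proof}
Let $\beta(x,\delta)=\liminf_TT^R\mu\{y:\rho_T(x,y)<\delta\}$. There is a compact symmetric $Q\subset G$ with $\mu^2(Q*\mc W(\delta/5))>0$. For $w$ in this set, \eqref{eq:bowen} gives $\liminf_T T^R\vol\{g\in OQ:\rho_T(g*w)<\delta/2\}>0$. Integrating in $y$ and using Fatou's lemma, we find that $\beta(x,\delta/2)\ge c>0$ on a set of positive measure. Since $\beta(u_tx,\delta)\ge\beta(x,\delta/2)$ for all $t$, ergodicity gives $\beta(x,\delta)\ge c$ almost everywhere.

Let $\psi_1,\dots,\psi_n$ be as in the statement, and let $\psi$ be the center of the ball. The flow on $Y$ is ergodic. So for almost every $y$ and large $T$, the $\rho_T$-balls of radius $\delta$ about the points $\psi_i(y)$ are disjoint, and lie in the ball of radius $\epsilon_0$ about $\psi(y)$. Lemma \ref{lem:ball}(b) gives $nc\le C$.
\end{proof}

The {\it component} of $\psi\in\mc F(Y)$ is the set of points joined to it by finite chains with steps at most $\epsilon_2$.

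\begin{lemma}\label{lem:saturated}
There is an extension $\phi:Y\to X$ such that the component $M$ of $\phi$ generates the $\sigma$-algebra of $Y$, and such that $M$ is also the component of $\phi$ in $\mc F(Y')$ for every extension $Y'$ of $Y$.
\end{lemma}

\begin{proof}
We build extensions $X=Y_0\leftarrow Y_1\leftarrow\cdots$, choosing a countable dense subset of each $\mc F(Y_i)$. At step $n$ we treat a pair $(\psi,j)$, where $\psi$ is in one of the dense sets already chosen and $j\ge1$ is an integer. We arrange that every pair is treated at some step. Among the extensions of $Y_n$, choose $Y_{n+1}$ to maximize the number of points at mutual distances at least $1/j$ in the closed $2\epsilon_2$-ball about $\psi$. This is possible by Lemma \ref{lem:compact}. In any further extension, every point of this ball is then within $1/j$ of $\mc F(Y_{n+1})$.

Let $Y_\infty$ be the inverse limit, $\phi$ its map to $X$, and $\mc F_0\subset\mc F(Y_\infty)$ the closure of $\bigcup_n\mc F(Y_n)$. In any extension of $Y_\infty$, a map within $\epsilon_2$ of $\mc F_0$ is within $1/j$ of $\mc F_0$ for all $j$, so it lies in $\mc F_0$. Hence the component $M$ of $\phi$ lies in $\mc F_0$ and does not grow in extensions. Let $Y$ be the factor of $Y_\infty$ generated by $M$. Every extension of $Y$ has an ergodic joining with $Y_\infty$ over $Y$, so $Y$ has the required properties.
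\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:model}]
Take $(Y,\nu)$, $\phi$ and $M$ from Lemma \ref{lem:saturated}. Let $H$ be the group of automorphisms $h$ of $(Y,\nu)$ which commute with $G$ and satisfy $M\circ h=M$. As $M$ is closed, $H$ is Polish in the weak topology. Let $K=\{h\in H:\phi\circ h=\phi\}$.

{\it $H$ is locally compact.} Closed $2\epsilon_2$-balls in $M$ are compact by Lemma \ref{lem:compact}. By induction, the set $M_n$ of points reached from $\phi$ in at most $n$ steps is relatively compact. If $h\in H$ and $\bar\rho(\phi\circ h,\phi)\le\epsilon_2$, then $M_n\circ h^{\pm1}\subset M_{n+1}$. So any sequence of such $h_k$ has a subsequence along which $\psi\circ h_k$ and $\psi\circ h_k^{-1}$ converge for all $\psi\in M$. Since $M$ generates, this subsequence converges in $H$. Thus $H$ is locally compact and $K$ is compact. By Mackey's theorem \cite{Mack} we may assume that $G\times H$ acts on $Y$ by a Borel action.

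{\it $M=\phi\circ H$ and $X=K\backslash Y$.} Let $\psi\in M$. Form the relatively independent joining of two copies of $Y$ over the identification $\psi(y)=\phi(y')$, and let $Y'$ be a typical ergodic component. The component of $\psi\circ\pr_1=\phi\circ\pr_2$ in $\mc F(Y')$ equals both $M\circ\pr_1$ and $M\circ\pr_2$. The two coordinates therefore generate the same $\sigma$-algebra, and $Y'$ is the graph of some $h\in H$ with $\psi=\phi\circ h$. Taking $\psi=\phi$, we see that the relative product over $\phi$ is an average of graphs of elements of $K$. So a $K$-invariant $f\in L^2(\nu)$ has the same norm as its conditional expectation on $X$, and is $\phi$-measurable. Hence $X=K\backslash Y$, after discarding invariant null sets.

{\it $G\times H$ is transitive.} Let $\mc R\subset X\times X$ be the image of the orbit relation of $G\times H$. Let $\lambda$ be an ergodic $G$-invariant self-joining of $X$ with $\rho(\lambda)<\epsilon_2$. Join $\lambda$ ergodically with $Y$, identifying its first coordinate with $\phi$. Its second coordinate becomes a factor map within $\epsilon_2$ of $\phi$, which must be $\phi\circ h$ for some $h\in H$. So $\lambda(\mc R)=1$. Proposition \ref{prop:joinings} now gives $m(\mc R)>0$, and since $G*\mc R=\mc R$ we get $\mu^2(\mc R)>0$. The preimage of $\mc R$ in $Y\times Y$ is the orbit relation, so some orbit has positive measure. By ergodicity $Y=(G\times H)/\Lambda$, where $\Lambda$ is closed and has finite covolume.

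{\it $\Lambda$ is discrete.} Ergodicity of $G$ forces the projection of $\Lambda$ to $H$ to be dense. So $\Lambda\cap H$ is normal in $H$. It then acts trivially on $Y$, and is trivial. Thus $\Lambda$ injects continuously into $G$, and is a Lie group. Its image is Zariski dense by the Borel density theorem, so its Lie algebra is an ideal of $\mf g$. Suppose this ideal is $\mf g$. Then $\Lambda$ maps onto $G$, so $H$ acts simply transitively on $Y$ and is compact. The finite-dimensional $H$-isotypic subspaces of $L^2(Y)$ are $G$-invariant, which contradicts mixing. Hence $\Lambda$ is a lattice.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slow}]
The lower bound was proved after Lemma \ref{lem:ball}. Propositions \ref{prop:sync} and \ref{prop:model} give (i)$\Rightarrow$(iii), Proposition \ref{prop:upper} gives (iii)$\Rightarrow$(ii), and (ii)$\Rightarrow$(i) is trivial.
\end{proof}

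\section{Stability of Approximate Joinings in Higher Rank}\label{sec:stability}

In this section $G$ has real rank at least two and $X$ is essentially free. We discard the points with nontrivial stabilizer. Fix an auxiliary cocompact lattice $\Gamma\subset G$, with a finite symmetric generating set $\Sigma$. We use two facts: $\Gamma$ has property (T), and its finite-dimensional real representations are completely reducible. The latter follows from the vanishing of $H^1(\Gamma,\cdot)$ for all such representations \cite[Theorem IX.6.15]{Mar}.

Let $0<r\le1$. A Borel set $B$ of pairs is {\it $(r,\eta,\delta)$-invariant} if it is $r$-separated and
\[ m\{w\in B:\dist(\gamma\cdot w,B)>\eta\}\le\delta\qquad\text{for all }\gamma\in\Sigma . \]
There are two errors here, a drift $\eta$ along the orbits and a loss of mass $\delta$. A set $B'$ is an {\it $(\eta,\delta)$-perturbation} of $B$ if, after removing measure at most $\delta$ from each, there is a Borel bijection between them which moves points by at most $\eta$.

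\begin{theorem}\label{thm:stab}
There are $c_0,C>0$, depending only on $G$, $\Gamma$ and $\Sigma$, with the following property. If $\eta\le c_0r$, then every $(r,\eta,\delta)$-invariant set has a $(C\eta,C\delta)$-perturbation which is invariant, modulo $m$-null sets, under the diagonal action of $\Gamma$.
\end{theorem}

We reduce the two errors in turn. When $\eta/r$ is small, let $\varphi_\gamma(w)$ be the unique point of $B$ within $\eta$ of $\gamma\cdot w$, if there is one. This partial map of $B$ is injective, so it preserves $m$ by (M1) and (M4). For a word $\omega$ of length $n$ in $\Sigma$, the corresponding composition $\varphi_\omega$ is defined outside a set of measure at most $n\delta$.

\subsection{Reducing the Loss of Mass}

Property (T) was used to improve almost invariant sets in finite graphs by G. Kun \cite{Kun}. We need a version which tolerates drift.

\begin{lemma}\label{lem:hilbert}
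There is $C_0$ such that for every $\xi>0$ there are a finitely supported probability $p$ on $\Gamma$, a number $\xi'\in(0,1)$, and a finite set $F\subset\Gamma$ containing $e$, $\Sigma$, $\operatorname{supp}p$ and $\Sigma\operatorname{supp}p$, with the following property. Let $(f_g)_{g\in F}$ be vectors in a Hilbert space such that, for $\gamma\in\Sigma$ and whenever the indices lie in $F$,
\[ \|f_\gamma-f_e\|^2\le3,\qquad\big|\,\|f_{\gamma g}-f_{\gamma h}\|^2-\|f_g-f_h\|^2\big|\le\xi' . \]
Then $\|\sum_g p(g)f_g-f_e\|\le C_0$, and $\|\sum_g p(g)(f_{\gamma g}-f_g)\|\le\xi$ for $\gamma\in\Sigma$.
\end{lemma}

\begin{proof}
Suppose first that $(f_g)_{g\in\Gamma}$ is an orbit of an affine isometric action. By property (T), the fixed point nearest to $f_e$ is at a uniformly bounded distance from it, and the averages of the orbit under the lazy random walk converge to this point at a uniform exponential rate. So for $p$ a high power of this walk, the conclusions hold with $C_0-1$ and $\xi/2$. If no $F$ and $\xi'$ worked for this $p$, a subsequence of the kernels $\|f_g-f_h\|^2$ of counterexamples would converge to a left-invariant conditionally negative definite kernel on $\Gamma$. Such a kernel comes from an affine isometric action, and the norms in the conclusion are continuous functions of the kernel. This is a contradiction.
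\end{proof}

\begin{lemma}\label{lem:mass}
There are $c_1>0$ and $C_1\ge2$ such that, if $\eta\le c_1r$, every $(r,\eta,\delta)$-invariant set $B$ has a $(C_1\eta,C_1\delta)$-perturbation which is $(r/C_1,C_1\eta,\delta/2)$-invariant.
\end{lemma}

\begin{proof}
We may assume $\eta,\delta>0$. Apply Lemma \ref{lem:hilbert} with $\xi=(100|\Sigma|(C_0+1))^{-1}$. Fix $q\ge3$ with $\|\Ad(\gamma)\|\le q$ for $\gamma\in\Sigma$. Write $gB$ for $g\cdot B$. For $g,h\in F$ let
\[ k_\tau(g,h)=m\{w\in gB:\dist(w,hB)>\tau\}. \]
There is $C_F$ such that the sets $gB$, $g\in F$, are $r/C_F$-separated and, by composing the maps $\varphi_\gamma$, $k_\tau(g,h)\le C_F\delta$ for $\tau\ge C_F\eta$. The quantities
\[ \Theta(\tau)=\sum_{g,h\in F}\big(k_{\tau/q}(g,h)-k_{q\tau}(g,h)\big) \]
telescope along $\tau=C_F\eta q^{2j+1}$, $j\ge0$. So we can fix such a $\tau$, at most a constant times $\eta$, with $\Theta=\Theta(\tau)\le\xi'\delta/10$. If $c_1$ is small, $\tau$ is much smaller than $r/(q^2C_F)$.

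Let $\Omega=\bigcup_{g\in F}gB$. Call $w\in\Omega$ {\it ambiguous} if some point of $\Omega$ is at a distance in $(\tau/q,q\tau]$ from it. Each $hB$ has at most one point within $q\tau$ of $w$, so the ambiguous points have measure at most $\Theta$. The graph on $\Omega$ joining points at distance at most $\tau$ has bounded degree, so it has a maximal independent Borel set $N$. Choose a Borel map $\pr:\Omega\to N$ moving points by at most $\tau$. It is injective on each $gB$. If $w$ is not ambiguous, then $N$ has exactly one point within $\tau/q$ of $w$, and for $w'\in\Omega$,
\begin{equation}\label{eq:cluster}
\pr(w')=\pr(w)\iff\dist(w,w')\le\tau/q\iff\dist(w,w')\le q\tau .
\end{equation}

Let $f_g\in L^2(N,m)$ be the indicator function of $\pr(gB)$. These sets have equal measure, so \eqref{eq:cluster} gives $|\,\|f_g-f_h\|^2-2k_\tau(g,h)|\le2\Theta$. Also $k_{q\tau}(g,h)\le k_\tau(\gamma g,\gamma h)\le k_{\tau/q}(g,h)$. Hence Lemma \ref{lem:hilbert} applies to the vectors $f_g/\sqrt\delta$. With $f=\sum p(g)f_g$ and $f^\gamma=\sum p(g)f_{\gamma g}$, we get
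\[ \|f-f_e\|\le C_0\sqrt\delta,\qquad\|f^\gamma-f\|\le\xi\sqrt\delta . \]
For $s\in[1/2,3/4]$ let $B_s=\{f>s\}$. By Chebyshev's inequality, $\pr$ exhibits $B_s$ as a $(\tau,16C_0^2\delta)$-perturbation of $B$. Since $s\ge1/2$, any two points of $B_s$ lie in a common $\pr(gB)$. So $B_s$ is $r/(2C_F)$-separated.

Fix $\gamma\in\Sigma$. For $w\in B_s$ choose, in a Borel way, $g\in\operatorname{supp}p$ and $w_0\in gB$ with $\pr(w_0)=w$. Put $w'=\pr(\gamma\cdot w_0)$. Then $\dist(\gamma\cdot w,w')\le(q+1)\tau$, so $w\mapsto w'$ is injective and preserves $m$. Outside a set of measure $2\Theta$, neither $w_0$ nor $\gamma\cdot w_0$ is ambiguous. In that case \eqref{eq:cluster} shows that $w\in\pr(hB)$ implies $w'\in\pr(\gamma hB)$ for $h\in\operatorname{supp}p$, so $f^\gamma(w')\ge f(w)>s$. Therefore
\[ m\{w\in B_s:\dist(\gamma\cdot w,B_s)>(q+1)\tau\}\le2\Theta+m\{f\le s<f^\gamma\}. \]
On the set $\{f\le3/4,\ f^\gamma>1/2\}$, either $|f-f_e|\ge1/4$ or $|f^\gamma-f_e|\ge1/2$. So this set has measure at most $20(C_0+1)^2\delta$. By Cauchy--Schwarz,
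\[ \int_{1/2}^{3/4}m\{f\le s<f^\gamma\}\,ds\le5(C_0+1)\xi\delta . \]
Thus some $s$ satisfies $\sum_\gamma m\{f\le s<f^\gamma\}\le\delta/5$. As $2\Theta\le\delta/5$, this $B_s$ has the required properties.
\end{proof}

\subsection{Reducing the Drift}

To first order the drift is a cocycle with values in $\mf g$. We trivialize it by means of its boundary values, as in a linearized form of quasi-isometric rigidity \cite{KL}. The next lemma assembles the boundary values using only finitely many relations. The construction is of the kind studied for finite Chevalley groups by M. Ronan and S. Smith \cite{RS}.

Call a subspace of $\mf g$ {\it contracted} if it lies in the sum of the negative eigenspaces of some $\R$-diagonalizable $\ad_Y$. Let $\mc N$ be the union of the contracted subspaces. Let $\tilde{\mf g}$ be the real vector space generated by symbols $[\ell]$, $\ell\in\mc N$, subject to the relations that $\ell\mapsto[\ell]$ be linear on each contracted subspace. Then $G$ acts on $\tilde{\mf g}$ as an abstract group, and $\pi[\ell]=\ell$ defines an equivariant linear map $\pi:\tilde{\mf g}\to\mf g$.

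\begin{lemma}\label{lem:algebra}
The map $\pi$ has a $\Gamma$-equivariant linear section.
\end{lemma}

\begin{proof}
Let $\mf n^\pm$ be the sums of the positive and of the negative restricted root spaces. For a simple root $\alpha$, put $\mf u_\alpha^\pm=\mf g_{\pm\alpha}+\mf g_{\pm2\alpha}$, and let $\mf n_\alpha^\pm$ be the sum of the remaining root spaces in $\mf n^\pm$. The group $G_\alpha$ generated by $\exp\mf u_\alpha^+$ and $\exp\mf u_\alpha^-$ normalizes $\mf n^\pm_\alpha$. Since the rank is at least two, $\mf n_\alpha^\pm\ne0$. These two subalgebras generate an ideal, so $\exp\mf n_\alpha^+$ and $\exp\mf n_\alpha^-$ generate $G$.

Let $M_\alpha$ be the span of the symbols $[\ell]$ with $\ell\in\Ad(G_\alpha)(\mf u_\alpha^+\cup\mf u_\alpha^-)$. Each of the four spaces $\mf u_\alpha^\pm+\mf n_\alpha^\pm$, with independent signs, corresponds to a system of positive roots and is contracted. So $\R\ell+\mf n_\alpha^\pm$ is contracted for every such $\ell$. For $n\in\exp\mf n_\alpha^\pm$ we have $\Ad(n)\ell-\ell\in\mf n_\alpha^\pm$. By linearity,
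\begin{equation}\label{eq:alg}
nv-v=[\Ad(n)\pi(v)-\pi(v)]\in[\mf n_\alpha^\pm]\qquad(v\in M_\alpha,\ n\in\exp\mf n_\alpha^\pm).
\end{equation}
In particular $M_\alpha\cap\ker\pi$ is fixed pointwise by $G$.

Put $M=[\mf n^+]+[\mf n^-]+\sum_\beta M_\beta$, summing over the simple roots. We claim that $M$ is invariant under $\exp\mf u_\alpha^\pm$. Indeed, $[\mf n^\pm]\subset M_\alpha+[\mf n_\alpha^\pm]$, and both summands are $G_\alpha$-invariant. For $\beta\ne\alpha$ we have $\mf u_\alpha^\pm\subset\mf n_\beta^\pm$, so \eqref{eq:alg} applies to $M_\beta$. This proves the claim. The groups $\exp\mf u_\alpha^\pm$ generate $G$ as $\alpha$ varies, so $M$ is $G$-invariant and $\pi(M)=\mf g$.

The space $M^G$ of fixed vectors has finite codimension in $M$, and $\pi(M^G)=0$. Let $M_0$ be a complement to it, and $M_1=M_0+\sum_{\gamma\in\Sigma}\gamma M_0$. Since $M_1=M_0+(M_1\cap M^G)$, the finite-dimensional space $M_1$ is $\Gamma$-invariant. It maps onto $\mf g$, and complete reducibility gives the section.
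\end{proof}

\begin{lemma}\label{lem:gauge}
There are $c_2>0$ and $C_2\ge1$, and for each integer $L\ge1$ a constant $C(L)$, with the following property. If $\eta\le r/C(L)$, then every $(r,\eta,\delta)$-invariant set $B$ has a $(C(L)\eta,0)$-perturbation which is $(r/2,\ C_2e^{-c_2L}\eta,\ C_2L\delta)$-invariant.
\end{lemma}

\begin{proof}
We will use a bounded number of words in $\Sigma$, each of length $O(L)$ and independent of $w$. Outside a subset of $B$ of measure $O(L\delta)$, all the corresponding maps $\varphi_\omega$ are defined, and we consider only such $w$. Implied constants do not depend on $L$ unless this is indicated.

If $\omega$ represents $g\in\Gamma$, write $\varphi_\omega(w)=\exp(c(g,w))*(g\cdot w)$, with $c(g,w)=O_L(\eta)$. When $\eta/r$ is small in terms of $L$, separation shows that this does not depend on the word $\omega$. Put $F_w(g)=\Ad(g)^{-1}c(g,w)$. The Campbell--Hausdorff formula gives, for $\gamma\in\Sigma$,
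\begin{align}
F_w(\gamma g)&=F_w(g)+\Ad(\gamma g)^{-1}c(\gamma,\varphi_\omega w)+O_L(\eta^2),\label{eq:left}\\
F_w(g\gamma)&=F_w(\gamma)+\Ad(\gamma)^{-1}F_{\varphi_\gamma w}(g)+O_L(\eta^2).\label{eq:right}
\end{align}
Let $\inner{\cdot}{\cdot}$ be the Killing form. Write $\approx$ for equality up to $O(e^{-cL}\eta)+O_L(\eta^2)$, with some $c>0$.

Call a sequence $g_L\in\Gamma$ {\it adapted} to $\ell\in\mc N$ if $g_L$ has word length $O(L)$ and $\|\Ad(g_L)\ell\|$ decays exponentially in $L$. If $Y$ contracts a subspace, then lattice points at bounded distance from $\exp(LY)$ form a sequence adapted to all its elements. If $g_L$ and $g'_L$ are both adapted to $\ell$, then
\begin{equation}\label{eq:indep}
\inner{\ell}{F_w(g_L)}\approx\inner{\ell}{F_w(g'_L)} .
\end{equation}
To see this, use the norm given by a Cartan involution. Then $g\mapsto\|\Ad(g)\ell\|^2$ descends to a function on the symmetric space, which is convex because it is a positive combination of exponentials along each geodesic. Following the geodesic between the two points, we get a path from $g_L$ to $g'_L$ with $O(L)$ steps $g\to\gamma g$, along which $\|\Ad(g)\ell\|$ stays exponentially small. Summing \eqref{eq:left} along this path proves \eqref{eq:indep}.

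For each $\ell$ fix an adapted sequence, and put $\Phi_w([\ell])=\inner{\ell}{F_w(g_L)}$. Extend $\Phi_w$ linearly to formal combinations of symbols. By \eqref{eq:indep}, $\Phi_w\approx0$ on any given defining relation of $\tilde{\mf g}$. If $g_L$ is adapted to $\Ad(\gamma)\ell$, then $g_L\gamma$ is adapted to $\ell$. So \eqref{eq:right} and \eqref{eq:indep} give
\begin{equation}\label{eq:equiv}
\Phi_w([\ell])\approx\inner{\ell}{F_w(\gamma)}+\Phi_{\varphi_\gamma w}([\Ad(\gamma)\ell]).
\end{equation}

Lift the section of Lemma \ref{lem:algebra} to a linear map $\sigma$ from $\mf g$ to formal combinations of symbols. For $Y$ in a basis of $\mf g$ and $\gamma\in\Sigma$, the difference $\gamma\sigma(Y)-\sigma(\Ad(\gamma)Y)$ is a finite combination of defining relations. Only these finitely many symbols and relations are used, and they do not depend on $L$. This justifies the bound on the number of words and the uniformity of the constants.

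Define $b(w)\in\mf g$ by $\inner{Y}{b(w)}=\Phi_w(\sigma(Y))$ wherever this makes sense, and put $b=0$ elsewhere on $B$. Then $b=O_L(\eta)$. By \eqref{eq:equiv},
\[ \inner{Y}{b(w)}\approx\inner{Y}{F_w(\gamma)}+\inner{\Ad(\gamma)Y}{b(\varphi_\gamma w)}, \]
that is, $b(\varphi_\gamma w)\approx\Ad(\gamma)b(w)-c(\gamma,w)$. Let $B'=\{\exp(b(w))*w:w\in B\}$. We have
\[ \gamma\cdot\big(\exp(b(w))*w\big)=\big(\exp(\Ad(\gamma)b(w))\exp(-c(\gamma,w))\big)*\varphi_\gamma w, \]
and this point is within $O(e^{-cL}\eta)+O_L(\eta^2)$ of $\exp(b(\varphi_\gamma w))*\varphi_\gamma w\in B'$. If $C(L)$ is large enough, the quadratic error is absorbed and $B'$ is $r/2$-separated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Apply Lemma \ref{lem:gauge}, and then apply Lemma \ref{lem:mass} $k=\lceil\log_2(2C_2L)\rceil$ times. The cost $C_1^k$ is polynomial in $L$, while the gain in drift is exponential. Put $\theta=1/(2C_1^k)$, and fix $L$ with $C_1^kC_2e^{-c_2L}\le\theta/2$. If $\eta/r\le\min\{c_1,1/C(L)\}$, all the steps are permitted. They produce a $(C_3\eta,C_3\delta)$-perturbation which is $(\theta r,\theta\eta/2,\delta/2)$-invariant, for some constant $C_3$.

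Iterating, we get $(r_n,\eta_n,\delta_n)$-invariant sets $B_n$, with $r_n=\theta^nr$, $\eta_n=(\theta/2)^n\eta$ and $\delta_n=2^{-n}\delta$. Outside a set of measure $2C_3\delta_n$, a point of $B_n$ is matched at all later stages. It then converges to a point at distance at most $2C_3\eta_n$, which is less than $r_n/4$ if $c_0$ is small. So the limit map is injective, and preserves $m$. The sets of limits increase with $n$. Their union $B_\infty$ has finite measure, and is a $(2C_3\eta_n,4C_3\delta_n)$-perturbation of $B_n$ for every $n$.

It follows that, for $\gamma\in\Sigma$, $\dist(\gamma\cdot w,B_\infty)=O(\eta_n)$ outside a subset of $B_\infty$ of measure $O(\delta_n)$. Hence $\dist(\gamma\cdot w,B_\infty)=0$ for almost every $w\in B_\infty$. By (M2), $\gamma\cdot w\in B_\infty$ almost everywhere.
\end{proof}

\section{The Entropy Gap}\label{sec:gap}

We now prove Theorem \ref{thm:gap}. The spaces $G/\Gamma$ satisfy (i), so by \cite{SZ} we may assume that the action is free. We show that small entropy produces almost invariant sets of pairs near the diagonal.

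\subsection{A Random Walk on Nearby Pairs}

After discarding an invariant null set, $X$ has a cocompact cross-section \cite[Theorem 4.2]{KPV}. This is a Borel set $\mc C$ such that $g\mc C\cap\mc C=\emptyset$ for all small $g\ne e$, together with a bounded Borel map $j:X\to G$ satisfying $j(x)x\in\mc C$. The set
\[ B^0=\{(x,y):j(x)y\in\mc C\} \]
is $r$-separated for some $r\in(0,1]$.

Let $\alpha$ be normalized Haar measure on a compact set which contains $O^2$ and is bi-invariant under a maximal compact subgroup. For $b\in A$ let $p_b=\alpha*\delta_b*\alpha$. The density of $p_b$ at any point of $ObO$ is at least a constant times $\vol(O\cap b^{-1}Ob)$. So by \eqref{eq:bowenA},
\begin{equation}\label{eq:density}
\frac{dp_b}{d\vol}\ge c\,e^{-J(b)}\quad\text{on }ObO,
\end{equation}
with $c>0$ depending only on $G$.

Fix $b\in A$, $\epsilon>0$, and a compact symmetric set $Q\subset G$ containing $O$ and $\operatorname{supp}p_b$. Let $\eta>0$ be small in terms of $Q$, $\epsilon$ and $r$. For $g\in Q$ and $w\in B^0$, let $\varphi_g(w)$ be the point of $B^0$ within $\sqrt\eta$ of $g\cdot w$, if there is one. These partial maps are injective and preserve $m$. Put
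\[ W=\{w\in B^0:\dist(g\cdot w,B^0)\le\eta\text{ and }\rho(g\cdot w)\le\epsilon\text{ for all }g\in Q\}. \]
Separation of $B^0$ gives
\begin{equation}\label{eq:local}
\varphi_g(\varphi_hw)=\varphi_{gh}(w)\qquad(w\in W;\ g,h,gh\in Q),
\end{equation}
both sides being defined. Define isometries $\Pi(g):L^2(W,m)\to L^2(B^0,m)$ by $\Pi(g)f=f\circ\varphi_g^{-1}$, extended by zero. For a measure $\nu$ on $Q$, write $\Pi(\nu)=\int\Pi(g)\,d\nu(g)$. Then $\mc L=1_W\Pi(p_b)$ is the operator of the $p_b$-random walk killed on leaving $W$.

\begin{lemma}\label{lem:survival}
We have $h_\mu(b)\ge J(b)$. Moreover $\|\mc L\|\ge c_*e^{J(b)-h_\mu(b)}$, where $c_*\in(0,1)$ depends only on $G$.
\end{lemma}

\begin{proof}
We may assume $h_\mu(b)<\infty$. Let $\eta'$ be much smaller than $\eta$. There is a finite partition $\mc P$ such that every pair $w$ of points in the same atom satisfies
\[ \dist(g\cdot w,B^0)<\eta',\qquad\rho(g\cdot w)\le\epsilon/2\qquad(g\in QO). \]
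Indeed, divide a large compact subset of $G$ into finitely many small cells, record which cells meet $\{g:gx\in\mc C\}$, and refine by a partition of $X$ into sets of small diameter. For a pair within $\eta'$ of $B^0$, a bar will denote the nearest point of $B^0$.

Let $E_n$ be the set of pairs in the same atom of $\mc P_n=\bigvee_{i=0}^nb^{-i}\mc P$, and let $W_n=\{\bar w:w\in E_n\}$. By Jensen's inequality, $\mu^2(E_n)\ge e^{-H(\mc P_n)}\ge e^{-nh_\mu(b)-o(n)}$.

Suppose $w$ and $g*w$ lie in $E_n$, with $|g|<2\eta'$. Then $|b^igb^{-i}|<2\eta'$ for all $i\le n$. For if this holds for $i-1$, then at time $i$ the two pairs are much closer than $r$, so they lie within $\eta'$ of the same point of $B^0$. By (M3) and \eqref{eq:bowenA}, $\mu^2(E_n)\le Ce^{-nJ(b)}m(W_n)$. Thus
\begin{equation}\label{eq:Wn}
m(W_n)\ge e^{n(J(b)-h_\mu(b))-o(n)} .
\end{equation}
Since $m(W_n)\le m(B^0)<\infty$, the first claim follows.

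For $o_0,\dots,o_n\in O$ put $g_i=o_ibo_{i-1}^{-1}$. If $w\in E_n$, the points $w_i=\overline{o_ib^i\cdot w}$ lie in $W$, and satisfy $w_0=\varphi_{o_0}(\bar w)$ and $w_i=\varphi_{g_i}(w_{i-1})$. So the set of points of $W$ which survive the steps $g_1,\dots,g_n$ has measure at least $m(W_n)$.

The substitution $(o_0,\dots,o_n)\mapsto(o_0,g_1,\dots,g_n)$ preserves Haar measure. If $o_0$ and $o_0'$ occur with the same $g_1,\dots,g_n$, then $o_0^{-1}o_0'\in O^2\cap b^{-n}O^2b^n$. Hence the image of Haar measure on $O\times\dots\times O$ under the map to $(g_1,\dots,g_n)$ has density at most $Ce^{-nJ(b)}$. By \eqref{eq:density} it is at most $C^{n+1}p_b^{\otimes n}$, with $C$ depending only on $G$. Therefore
\[ \vol(O)^{n+1}m(W_n)\le C^{n+1}\inner{\mc L^n1_W}{1_W}\le C^{n+1}m(B^0)\|\mc L\|^n . \]
Take $n$th roots and use \eqref{eq:Wn}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gap}}

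By M. Cowling's theorem \cite{Cow}, matrix coefficients of unit vectors fixed by a maximal compact subgroup tend to zero at infinity, uniformly over all unitary representations $\sigma$ of $G$ without invariant vectors. So there is $t_0=t_0(G)>0$ such that, for all these representations,
\begin{equation}\label{eq:cowling}
\|\sigma(p_b)\|<c_*/8\qquad\text{whenever }J(b)=t_0 .
\end{equation}
Put $\kappa=1/(2t_0)$. A Kronecker space has $h_\mu=J$ by Proposition \ref{prop:upper} and Lemma \ref{lem:survival}, and the two alternatives exclude each other. By Proposition \ref{prop:model}, it remains to show that $X$ is synchronizable if $h_\mu(a)<(1+\kappa)J(a)$ for some $a\in A$. Both sides scale linearly along the one-parameter subgroup through $a$. So we may choose $b\in A$ with $J(b)=t_0$ and $h_\mu(b)<J(b)+1/2$.

Fix $\epsilon>0$. Run the construction above for sets $Q_i$ exhausting $G$, with $\eta_i\to0$, obtaining sets $W^{(i)}$ and operators $\Pi_i$, $\mc L_i$. By Lemma \ref{lem:survival}, $\|\mc L_i\|>c_*/2$. So there are nonnegative unit vectors $f',f''$ with $\inner{\mc L_if'}{f''}\ge c_*/2$. Their average $f_i$ satisfies $\|f_i\|\le1$ and $\inner{\Pi_i(p_b)f_i}{f_i}\ge c_*/8$.

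Let $\Psi_i(g)=\inner{\Pi_i(g)f_i}{f_i}$ on $Q_i$, and $\Psi_i=0$ elsewhere. By \eqref{eq:local},
\[ \inner{\Pi_i(g)f_i}{\Pi_i(h)f_i}=\Psi_i(h^{-1}g) \]
for $g,h$ in any fixed compact set and large $i$. Pass to a subsequence along which $\Psi_i$ converges weak-$*$ in $L^\infty(G)$. The limit is of positive type, so it agrees almost everywhere with $\inner{\sigma(g)v}{v}$ for a unitary representation $\sigma$ and a vector with $\|v\|\le1$. By \eqref{eq:cowling}, the projection $v_0$ of $v$ to the invariant vectors is nonzero, and $\sigma(p_b)^kv\to v_0$.

Let $\nu$ be a high convolution power of $p_b$, and then take $i$ large. The function $f=\Pi_i(\nu)f_i\ge0$ is nonzero, and by \eqref{eq:local},
\[ \|f\circ\varphi_\gamma^{-1}-f\|=\|\Pi_i(\delta_\gamma*\nu)f_i-\Pi_i(\nu)f_i\|<\frac{\epsilon}{2|\Sigma|}\|f\|\qquad(\gamma\in\Sigma). \]
Hence $\sum_\gamma\|f^2\circ\varphi_\gamma^{-1}-f^2\|_1<\epsilon\|f^2\|_1$. Integrating over level sets, we find a set $B=\{f^2>s\}\subset B^0$ with $\sum_\gamma m(\varphi_\gamma B\,\triangle\,B)<\epsilon\,m(B)$. It is $(r,\sqrt{\eta_i},\epsilon\,m(B))$-invariant. It lies in $\bigcup_g\varphi_g(W^{(i)})$, so $\rho\le2\epsilon$ on it.

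For large $i$, Theorem \ref{thm:stab} applies to $B$. For small $\epsilon$ it gives a $\Gamma$-invariant set $B_\infty$ of finite positive measure such that $\lambda=m|_{B_\infty}/m(B_\infty)$ satisfies $\rho(\lambda)=O(\epsilon)$. The measure $\bar\lambda=\int_{G/\Gamma}g\cdot\lambda\,dg$ is $G$-invariant. As $\Gamma$ is cocompact, $\rho(\bar\lambda)\to0$ when $\epsilon\to0$.

By (M1), the marginals of $\bar\lambda$ vanish on $G$-invariant $\mu$-null sets. For any $\mu$-null set $N$, the set $\{x:\vol\{g:gx\in N\}>0\}$ is invariant and $\mu$-null. By Fubini's theorem the marginals are therefore absolutely continuous, and so equal $\mu$. The ergodic theorem now shows that $\bar\lambda$-almost every pair has $\mu$-generic coordinates, and that the function $d$ has mean $\rho(\bar\lambda)$. So $\bar\lambda(\mc W(\epsilon'))>0$ for every $\epsilon'>\rho(\bar\lambda)$. Each $g\cdot\lambda$ is absolutely continuous with respect to $m$, so $m(\mc W(\epsilon'))>0$. Thus $X$ is synchronizable. \qed

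\section{Calculation for Example \ref{ex:rankone}}\label{sec:calc}

\begin{proof}[Proof of Proposition \ref{prop:example}]
If $g$ lies in a compact fundamental domain and $0\le t\le T$, then $u_tg$ is returned to that domain by an element of $\Gamma$ of word length $O(\log T)$. The map $f^n$ is a translation composed with the shear $\xi_2\mapsto\xi_2+n\xi_1$. So the product of $\Bow_T(r)g$ with a rectangle of sides $r/\log T$ and $r$ keeps a small diameter up to time $T$. The proof of Proposition \ref{prop:upper} gives $S(\mc P,T,\epsilon)=O(T^3\log T)$. For $n$ iterates of $a$ it gives $O(ne^{nJ(a)})$ balls. Since $G/\Gamma$ is a factor, $h_\mu(a)=J(a)$.

Suppose $X$ is Kronecker. Then it is synchronizable, by Propositions \ref{prop:upper} and \ref{prop:sync}. Take $B$ and the joinings $\lambda$ from Proposition \ref{prop:joinings}, with $\epsilon$ small. Let $\lambda'$ be the projection of $\lambda$ to $(G/\Gamma)^2$. Nearby points of $G/\Gamma$ differ by a small element of $G$. So by the maximal inequality and the proof of Lemma \ref{lem:ball}, $\lambda'$ gives positive mass to $\{(x,u_sx):|s|\le1\}$. Applying $a(c)$ with $c\to0$, we see that it charges the diagonal. By ergodicity it is the diagonal joining.

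Thus $B$ lies, up to a null set, in the set of pairs in a common fiber over $G/\Gamma$. There $m$ is a multiple of the relative product measure. So almost every $\lambda$ is induced from a typical ergodic component of $f\times f$. These components are the Lebesgue measures on the tori $\{\xi_1'-\xi_1=\text{const}\}$, and are invariant under rotations of $\xi_2'$ alone. This bounds $\rho(\lambda)$ from below, independently of $\epsilon$, a contradiction.
\end{proof}

\end{document}
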